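\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{A-\arabic{assumption}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S_+}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}

\title[Transition to chaos in random neural networks]{Transition to chaos in random neural networks with non-symmetric couplings}
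\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sompolinsky, Crisanti and Sommers predicted in 1988 that a large neural network with independent random couplings becomes chaotic as soon as the coupling strength $g$ exceeds one.

We prove this transition in the regime where it was formulated: the size of the network tends to infinity first, and time afterwards. For every $g>1$, the Lyapunov exponent is positive, nearby trajectories become uncorrelated, and the autocorrelation decays exponentially. No stationarity is assumed. The couplings may be sparse, non-Gaussian and organized in several populations, in which case the threshold is the one predicted by Aljadeff, Stern and Sharpee. For one population, we also show that the Lyapunov exponent is of order $(g-1)^2$ near the threshold.

The proof starts from the tree expansion that Gueddari, Hachem and Najim use for non-symmetric Approximate Message Passing. We grade the trees by their number of leaves and control this number by a pinning inequality.
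\end{abstract}

\maketitle

\section{Introduction}

A random recurrent neural network is a system of $n\gg1$ differential equations coupled through a non-symmetric random matrix $W$:
\begin{equation}\label{eq:net}
\dot{\bs x}(t)=-\bs x(t)+W\phi(\bs x(t)),\qquad \bs x(t)\in\RR^n .
\end{equation}
The activation function $\phi$, typically $\tanh$, acts entrywise. For independent entries $W_{ij}\sim\mathcal N(0,g^2/n)$, Sompolinsky, Crisanti and Sommers \cite{SCS} predicted that the activity dies out if $g<1$ and is chaotic if $g>1$. This has become the reference example of high-dimensional chaos in theoretical neuroscience, see \cite{KS,CS,EWA}. Aljadeff, Stern and Sharpee \cite{ASS} extended the prediction to several cell types, with $g^2$ replaced by the spectral radius of a matrix of variances.

The mathematical literature deals mostly with the limit $n\to\infty$ on a bounded time interval. For noisy versions of \eqref{eq:net} and related models, this limit is obtained by large deviations in \cite{BAG,CT}, and its universality is studied in \cite{DLZ,Tou}. In discrete time, the limiting equations close on equal-time covariances, and sensitivity to initial conditions reduces to the study of scalar recursions \cite{MSS,MS}. Another line of work counts the equilibria of such systems \cite{WT,LLR}, which does not determine the behavior of trajectories. To our knowledge, the chaotic behavior of \eqref{eq:net} has remained unproved for $g>1$, even at the level of the limiting equations. The purpose of this article is to prove it.

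\subsection{The random matrix model}
We take $W_{ij}=\sqrt{s_{ij}}\,J_{ij}$, where the $J_{ij}$ are independent and standardized, and the variance profile $S=(s_{ij})$ is deterministic and possibly sparse. The neurons are split into $p$ populations. A neuron of population $a$ receives a total variance $M_{ab}$ from population $b$, and we set
\[
g=\big(\text{spectral radius of }M\big)^{1/2}.
\]
The model of \cite{SCS} corresponds to $p=1$ and $s_{ij}=g^2/n$.

\subsection{A primer to the mean-field prediction}
Let $p=1$. As $n\to\infty$, a coordinate of $\bs x$ behaves as a centered Gaussian process $X$ whose covariance solves
\begin{equation}\label{eq:dmft}
(1+\partial_t)(1+\partial_s)\Delta(t,s)=g^2\,\EE\,\phi(X(t))\phi(X(s)).
\end{equation}
The analysis of \cite{SCS,CS} postulates that $\Delta$ becomes a function of $t-s$. Equation \eqref{eq:dmft} is then an ordinary differential equation. For $g>1$ it has constant solutions, a continuum of periodic solutions, and a decaying solution. The last one is selected by a stability argument, and the Lyapunov exponent $\lambda$ is read from the ground state of a Schr\"odinger operator. For $\phi=\tanh$ this gives $\lambda\sim(g-1)^2/2$ as $g\downarrow1$.

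The difficulty is that the right-hand side of \eqref{eq:dmft} depends on the unknown variances $\Delta(t,t)$ and $\Delta(s,s)$, through a negative feedback with memory. A priori the solution could oscillate, or slow down forever. Our estimates hold whatever these variances do.

\subsection{Main result (informal)}
For every $g>1$ and in the limit $n\to\infty$, an infinitesimal random perturbation applied at any time grows exponentially. Two trajectories that start at a small normalized distance $\delta$ are almost orthogonal after a time $O(\log(1/\delta))$. The covariance $\Delta(t,s)$ decays exponentially in $|t-s|$, uniformly in time. For $g\le1$ the activity vanishes.

We build on the method of Gueddari, Hachem and Najim \cite{GHN}, which extends \cite{BLM,Hac} to non-symmetric matrices with a sparse variance profile. Polynomial iterations are expanded over labeled trees. Only labelings that cover each edge twice survive, and they produce Gaussian vectors with recursively defined covariances. See also \cite{JP} for an orthogonal form of this expansion. In \cite{GHN} the number of iterations is fixed. Here we use trees to study long times: the variance at time $t$ defines a probability distribution on trees, and chaos follows from the exponential growth of their number of leaves.

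\subsection{Outline of the article}
Section~\ref{sec:main} contains the assumptions and the results. Section~\ref{sec:trees} derives the limiting equations and their expansion. Section~\ref{sec:pin} proves the pinning inequality, and Section~\ref{sec:proof} the main theorem. The behavior near the threshold is treated in Appendix~\ref{app}.

\subsection{Notations}
We write $[n]=\{1,\dots,n\}$, $\langle\bs u,\bs v\rangle_n=n^{-1}\sum_iu_iv_i$, and $\|\cdot\|_n$ for the associated norm. The same average restricted to population $a$ is $\langle\cdot,\cdot\rangle_a$. Products of vectors are entrywise. The constants $c,C>0$ may change from line to line, and $u\asymp v$ means $cu\le v\le Cu$. We use the Bessel function
\[
I_0(x)=\sum_{k\ge0}\frac{(x/2)^{2k}}{k!^2}\asymp\frac{e^x}{\sqrt{1+x}},\qquad x\ge0 .
\]

A \emph{kernel} is a map $U=(U_a)_{a\in[p]}:\RR_+^2\to\RR^p$. Products, powers and inequalities of kernels are pointwise and componentwise. We set $|U|(t)=\max_aU_a(t,t)$ and
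\[
e_r(t,s)=e^{-(t-r)-(s-r)}1_{\{t,s\ge r\}}\bs1,\qquad
\cK U(t,s)=\int_0^t\!\!\int_0^se^{-(t-t')-(s-s')}\,MU(t',s')\,ds'dt' .
\]
We abbreviate $\cK_AU=\cK(AU)$. If $A$ is bounded, the sup norm of $\cK_A^k$ on $[0,T]^2$ is at most $(CT^2)^k/k!^2$. Hence, for $F$ locally bounded, $U=F+\cK_AU$ has the unique locally bounded solution $\sum_k\cK_A^kF$. Finally, $\cS$ is the set of continuous kernels whose components are pointwise non-negative, symmetric and positive semi-definite. It is stable under sums, under products (Schur's theorem) and under $\cK$.

\section{Chaos in random neural networks}\label{sec:main}

\subsection{The general framework}
Let $\bs\xi,\bs\zeta\in\RR^n$. For $\rho\in(0,1]$, let $\bs x^\rho$ be the solution of \eqref{eq:net} started from $\rho\bs\xi+\sqrt{1-\rho^2}\,\bs\zeta$, and let $\bs x=\bs x^1$. For $s\le t$, define the tangent vector $\bs y(s,t)$ by
\begin{equation}\label{eq:tangent}
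\partial_t\bs y=-\bs y+W\big(\phi'(\bs x(t))\,\bs y\big),\qquad \bs y(s,s)=\bs\zeta .
\end{equation}
It is the image of $\bs\zeta$ by the Jacobian matrix of the flow between times $s$ and $t$.

\subsection{Assumptions}

\begin{assumption}[entries]\label{A1}
The variables $(J_{ij})_{i,j\in[n]}$ are independent, centered and of variance one. For each $k$, $\sup_{n,i,j}\EE|J_{ij}|^k<\infty$. The spectral norm $\|W\|$ is bounded in probability.
\end{assumption}

\begin{assumption}[variance profile]\label{A2}
There is a sequence $K_n\to\infty$ such that $0\le s_{ij}\le C/K_n$ and each row of $S$ has at most $CK_n$ non-zero entries. There are a fixed $p$ and a partition $[n]=\cI_1\cup\dots\cup\cI_p$ such that $|\cI_a|/n\to\pi_a>0$ and
\[
\max_{i\in\cI_a}\Big|\sum_{j\in\cI_b}s_{ij}-M_{ab}\Big|\longrightarrow0,\qquad\text{with } M_{ab}>0,\quad a,b\in[p].
\]
\end{assumption}

\begin{assumption}[activation function]\label{A3}
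The function $\phi$ is bounded, $\phi(0)=0$, and $\phi'(x)=\int\cos(\omega x)\,\nu(d\omega)$ for a probability measure $\nu$ on $(0,\infty)$ with a finite second moment.
\end{assumption}

\begin{assumption}[initial vectors]\label{A4}
The vectors $\bs\xi,\bs\zeta$ have law $\mathcal N(0,q_0\mathrm{Id})$ with $q_0>0$, and $\bs\xi,\bs\zeta,W$ are independent.
\end{assumption}

\begin{remark}
By \cite{BvH}, the condition on $\|W\|$ holds under \ref{A2} if the $J_{ij}$ are uniformly sub-Gaussian, the column sums of $S$ are bounded and $K_n\ge\log n$. Assumption~\ref{A3} holds for $\tanh$, with $\nu(d\omega)=\omega\,d\omega/\sinh(\pi\omega/2)$. It also holds for $\arctan$, for $\sin$, and for the error function normalized by $\phi'(0)=1$.
\end{remark}

\subsection{Main results}
Proposition~\ref{prop:mf} below shows that the limits in probability
\[
\sC_\rho(t,s)=\lim_{n\to\infty}\langle\bs x(t),\bs x^\rho(s)\rangle_n,\qquad
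\chi(s,t)=\lim_{n\to\infty}\frac{\|\bs y(s,t)\|_n}{\|\bs\zeta\|_n}
\]
exist and are deterministic. We write $\sC=\sC_1$ and define the lower and upper Lyapunov exponents
\[
\lambda_-=\liminf_{t\to\infty}\frac{\log\chi(0,t)}t,\qquad \lambda_+=\limsup_{t\to\infty}\frac{\log\chi(0,t)}t .
\]

\begin{theorem}\label{thm:main}
Assume \ref{A1} to \ref{A4}. If $g\le1$, then $\sC(t,t)\to0$ and $\lambda_-=\lambda_+=g-1$.

If $g>1$, there are $c,C>0$, depending only on $M,\phi,q_0$, such that the following holds for all $0\le s\le t$ and $\rho\in(0,1)$.
\begin{enumerate}[label=(\alph*)]
\item \emph{Sustained activity:} $c\le\sC(t,t)\le C$.
\item \emph{Exponential instability:} $\chi(s,t)\ge c\,e^{c(t-s)}$. In particular $\lambda_->0$.
\item \emph{Decorrelation of nearby trajectories:} $0\le\sC_\rho(t,t)\le C(1-\rho)^{-1}e^{-ct}$.
\item \emph{Decay of the autocorrelation:} $0\le\sC(t,s)\le Ce^{-c(t-s)}$.
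\end{enumerate}
\end{theorem}

Items (a) and (d) exclude convergence to a fixed point, periodic motion and aging for the limiting process. The second result confirms the critical exponent predicted in \cite{SCS}.

\begin{theorem}\label{thm:crit}
Assume \ref{A1} to \ref{A4} with $p=1$. There are $\eps_0,c,C>0$, depending only on $\phi$, such that
\[
c\,(g-1)^2\le\lambda_-\le\lambda_+\le C\,(g-1)^2\qquad\text{for }1<g\le1+\eps_0 .
\]
\end{theorem}

\subsection{Examples}
The choice $s_{ij}=g^2/n$ is the model of \cite{SCS}. The choice $s_{ij}=g_{ab}^2/n>0$ for $(i,j)\in\cI_a\times\cI_b$ gives $M_{ab}=g_{ab}^2\pi_b$, and we recover the threshold of \cite{ASS}. For a sparse example, take any directed graph whose in-degrees and out-degrees all equal $d\ge\log n$, and put independent symmetric weights $\pm g/\sqrt d$ on its edges. Both theorems apply, whatever the geometry of the graph.

\subsection{Open questions}
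\begin{enumerate}
\item We do not prove that $\sC(t+\tau,t)$ converges as $t\to\infty$, nor that $\lambda_-$ and $\lambda_+$ equal the value computed in \cite{SCS}. Is this true for $\phi=\tanh$?
\item Our results take $n\to\infty$ first. What happens when $t\to\infty$ at fixed $n$?
\item Is a positive fraction of the Lyapunov spectrum positive, as observed in \cite{EWA}?
\end{enumerate}

\subsection{Outline of the proof}
The covariance $\Delta$ of the trajectory and the covariance $\Gamma$ of the tangent vector solve linear equations of the same form, with respective coefficients $Q$ and $P$. One has $P\ge Q$, with a uniform gap near the diagonal. On the diagonal this is the strict Gaussian Poincar\'e inequality, which is all that is needed in discrete time. In continuous time the two time variables drift apart, and one must show that they meet often enough. We prove that a return to the diagonal after a time $L$ has weight at least $c/L$. Since the harmonic series diverges, any gap near the diagonal produces an exponential gain. This is the mechanism of polymer pinning \cite{Gia}, and it gives (b).

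The ratio $\Gamma/\Delta$ on the diagonal is the mean number of leaves of a random tree. A second moment bound and a second use of pinning show that small trees have exponentially small weight. This gives (c) and (d). The number of leaves plays the role of the size of the spectral sample in the theory of noise sensitivity \cite{GPS}.

\section{The limiting equations: a combinatorial approach}\label{sec:trees}

\subsection{The limiting dynamics}
Consider a probability space generated by independent variables $\xi,\zeta\sim\mathcal N(0,q_0)$ and $G_{b,k}\sim\mathcal N(0,1)$, $b\in[p]$, $k\ge1$. Let $(h_k)$ be an orthonormal basis of its real $L^2$ space. For $V\in(L^2)^p$, put
\[
(\cW V)_a=\sum_b\sqrt{M_{ab}}\sum_k\EE[V_bh_k]\,G_{b,k}.
\]
These variables are jointly Gaussian, centered, independent of $(\xi,\zeta)$, and
\begin{equation}\label{eq:iso}
\EE\big[(\cW V)_a(\cW V')_a\big]=\sum_bM_{ab}\,\EE[V_bV_b'] .
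\end{equation}
Let $X^\rho$ solve the globally Lipschitz equation $\dot X=-X+\cW\phi(X)$ in $(L^2)^p$, with $X_a^\rho(0)=\rho\xi+\sqrt{1-\rho^2}\zeta$. Write $X=X^1$. These processes are jointly Gaussian. Define
\[
\Delta_{\rho,a}(t,s)=\EE X_a(t)X_a^\rho(s),\qquad\Delta=\Delta_1,\qquad q_a(t)=\EE X_a(t)^2 .
\]
Since $\phi$ is bounded, $X^\rho$ and $\dot X^\rho$ are bounded in $L^2$. Therefore
\begin{equation}\label{eq:apriori}
q_0e^{-2t}\le q_a(t)\le C,\qquad\text{and $\Delta_\rho$ is $C$-Lipschitz on $\RR_+^2$, uniformly in $\rho$.}
\end{equation}

\subsection{Description of the tree structure}
Let $T$ be a finite tree with root $\circ$, each vertex $u$ of which carries a monomial $m_u$ in two variables. Write $\bar u$ for the parent of $u$ and $T_u$ for the subtree rooted at $u$. Define $T^{(n)}\in\RR^n$ and, recursively, $T^\infty\in(L^2)^p$ by
\[
T_i^{(n)}=\sum_{\substack{\ell:T\to[n]\\ \ell(\circ)=i}}\ \prod_um_u(\xi_{\ell(u)},\zeta_{\ell(u)})\prod_{u\ne\circ}W_{\ell(\bar u)\ell(u)},
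\qquad
T^\infty=m_\circ(\xi,\zeta)\prod_{u:\,\bar u=\circ}\cW T_u^\infty .
\]
A \emph{tree polynomial} is a formal linear combination of trees. Gluing two trees at their roots multiplies their values. Adding a new root above the old one applies $W$, respectively $\cW$.

The next lemma is the counting argument of \cite[Section 4]{GHN}. We include it because it is short when $W_{ij}$ and $W_{ji}$ are independent: backtracking labelings are then negligible without any Onsager correction.

\begin{lemma}\label{lem:tree}
For every tree polynomial $R$, $|\cI_a|^{-1}\sum_{i\in\cI_a}R_i^{(n)}\to\EE R_a^\infty$ in probability.
\end{lemma}

\begin{proof}
Let $T$ have $\mu$ edges. In $\EE T_i^{(n)}$, group the labelings according to the partition of the vertices into classes of equal label. The quotient is a graph with $v$ vertices and $e$ distinct directed edges, oriented from parent to child. The expectation vanishes unless each directed edge is covered at least twice. Every class can be reached from the root along directed edges, so that $v-1\le e\le\mu/2$. For the same reason, by \ref{A2}, at most $(CK_n)^{v-1}$ labelings contribute, each of them $O(K_n^{-\mu/2})$.

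Up to $O(K_n^{-1/2})$, we may thus assume $v-1=e=\mu/2$. Then the root is alone in its class, and every other class consists of two vertices whose parents lie in one class. Such a partition is obtained by pairing the children of the root, gluing the two subtrees of each pair, and repeating the operation in each glued tree. Each edge of the quotient contributes a factor $s_{jk}$, and each class a moment of $(\xi,\zeta)$. Dropping the constraint that distinct classes have distinct labels costs $O(K_n^{-1})$. Summing over the labels, from the leaves to the root, replaces the factors $s_{jk}$ by entries of $M$ up to $o(1)$. On the other hand, Wick's formula and \eqref{eq:iso} give
\[
\EE T_a^\infty=\EE m_\circ(\xi,\zeta)\sum_{\substack{\text{pairings of the}\\\text{children of }\circ}}\ \prod_{\{u,u'\}}\ \sum_bM_{ab}\,\EE\big[T_{u,b}^\infty T_{u',b}^\infty\big],
\]
which is the same recursion. Hence $\EE T_i^{(n)}\to\EE T_a^\infty$ uniformly in $i\in\cI_a$.

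For $\EE T_i^{(n)}T_j^{(n)}$ with $i\ne j$, the same count applies with $2\mu$ edges and $v-2$ free classes. In the surviving terms each non-root class has exactly one incoming edge and the roots have none. The quotient is then made of two disjoint trees, so the covariance of $T_i^{(n)}$ and $T_j^{(n)}$ tends to zero uniformly. Second moments are bounded, and Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{From polynomials to the flow}
Call a tree polynomial \emph{linear} if it has the form $c_1\xi+c_2\zeta+WR$. The limiting values of linear tree polynomials are jointly Gaussian. For random vectors $\bs v\in\RR^n$ and $V\in(L^2)^p$, write $\bs v\rightsquigarrow V$ if for every $\delta>0$ there is a linear $R$ such that
\[
\max_a\|V_a-R_a^\infty\|_{L^2}\le\delta,\qquad\limsup_n\PP\big(\|\bs v-R^{(n)}\|_n>\delta\big)\le\delta .
\]
This relation is stable under linear combinations. By Lemma~\ref{lem:tree}, $\bs v\rightsquigarrow V$ and $\bs v'\rightsquigarrow V'$ imply $\langle\bs v,\bs v'\rangle_a\to\EE V_aV_a'$ in probability.

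\begin{lemma}\label{lem:closure}
Let $F(x,y)$ be $\phi(x)$ or $\phi'(x)y$. If $\bs v\rightsquigarrow V$ and $\bs v'\rightsquigarrow V'$, then $WF(\bs v,\bs v')\rightsquigarrow\cW F(V,V')$.
\end{lemma}

\begin{proof}
The function $\phi$ is Lipschitz. Since $\phi'$ is bounded and Lipschitz, the Cauchy--Schwarz inequality gives
\[
\|\phi'(\bs v)\bs v'-\phi'(\bs r)\bs r'\|_n\le\|\bs v'-\bs r'\|_n+C\|\bs v-\bs r\|_n^{1/2}\|\bs r'^2\|_n^{1/2},
\]
and the same bound holds in $L^2$. Choose first a linear approximant $R'$ of $\bs v'$, then a linear approximant $R$ of $\bs v$. Replacing the arguments of $F$ by these approximants causes an arbitrarily small error, both at finite $n$ and in the limit.

By Lemma~\ref{lem:tree}, the empirical law of $(R^{(n)},R'^{(n)})$ converges in probability, with all its moments, to a finite mixture of Gaussian laws. Polynomials are dense in the $L^2$ space of this mixture. We may therefore replace $F$ by a polynomial $\tilde F$, again with an arbitrarily small error. The tree polynomial $W\tilde F(R,R')$ is linear, and the errors remain small because $\cW$ is bounded and $\|W\|$ is bounded in probability.
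\end{proof}

We now express Gaussian expectations as power series. For odd $k$, let
\[
\beta_k(q)=\frac1{\sqrt{k!}}\int\omega^{k-1}e^{-q\omega^2/2}\nu(d\omega),\qquad
B_{k,a}(t,s)=\beta_k(q_a(t))\,\beta_k(q_a(s)),\qquad f(U)=\sum_{k\text{ odd}}B_kU^k .
\]
Each $B_k$ belongs to $\cS$. By \eqref{eq:apriori}, there is a constant $b_0>0$ such that $B_1,B_3\ge b_0$. If $(Z,Z')$ is centered Gaussian with variances $q,q'$ and covariance $u$, then
\[
\EE\sin(\omega Z)\sin(\omega'Z')=e^{-(q\omega^2+q'\omega'^2)/2}\sinh(\omega\omega'u),
\]
and the same formula holds with $\cos$ and $\cosh$. Take $q=q_a(t)$, $q'=q_a(s)$, $u=U_a(t,s)$ and integrate against $\nu\otimes\nu$. With termwise derivatives, we obtain
\begin{equation}\label{eq:price}
f^{(j)}(U)_a(t,s)=\EE\,\phi^{(j)}(Z)\phi^{(j)}(Z'),\qquad j=0,1,2 .
\end{equation}
In particular $0\le f'\le1$ and $|f''|\le C$ in the range $u^2\le qq'$. We set $P=f'(\Delta)$. For a bounded kernel $A\ge0$ and $r\le t$, we also set
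\begin{equation}\label{eq:Z}
Z_A^k(r,t)=(\cK_A^ke_r)(t,t)=e^{-2(t-r)}\!\!\iint\limits_{\substack{r<t_1<\dots<t_k<t\\ r<s_1<\dots<s_k<t}}\!\!MA(t_k,s_k)\cdots MA(t_1,s_1)\bs1\in\RR^p,
\end{equation}
where $A(\cdot,\cdot)$ acts as a diagonal matrix.

\begin{proposition}\label{prop:mf}
For every $a\in[p]$, in probability,
\[
\langle\bs x(t),\bs x^\rho(s)\rangle_a\to\Delta_{\rho,a}(t,s),\qquad
\langle\bs y(s,t),\bs y(s,t)\rangle_a\to q_0\sum_{k\ge0}Z_P^k(s,t)_a .
\]
Moreover,
\begin{equation}\label{eq:DE}
\Delta_\rho=\rho q_0e_0+\cK f(\Delta_\rho).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:closure} and induction, the Euler schemes of $\bs x^\rho$ and $X^\rho$ are related by $\rightsquigarrow$. On an event where $\|W\|$, $\|\bs\xi\|_n$ and $\|\bs\zeta\|_n$ are bounded, the error of the scheme tends to zero with the step, uniformly in $n$. Hence $\bs x^\rho(t)\rightsquigarrow X^\rho(t)$, which gives the first limit. As $\bs x^\rho$ and $\bs x$ have the same law, $X_a^\rho(t)$ has variance $q_a(t)$. Equation \eqref{eq:DE} then follows from Duhamel's formula, \eqref{eq:iso} and \eqref{eq:price}.

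Let $\bs y_\emptyset=\bs\zeta$ and $\bs y_{t_1\dots t_k}=W(\phi'(\bs x(t_k))\bs y_{t_1\dots t_{k-1}})$. By Lemma~\ref{lem:closure}, $\bs y_{t_1\dots t_k}\rightsquigarrow Y_{t_1\dots t_k}$, where $Y$ is defined by the same recursion with $\cW$ and $X$. The symmetry $\bs\zeta\to-\bs\zeta$ shows that the $a$-th components of the $Y$'s are uncorrelated with the process $X_a$. Being jointly Gaussian with it, they are independent of it. By \eqref{eq:iso} and induction,
\[
\EE\big[Y_{t_1\dots t_k}Y_{s_1\dots s_l}\big]=1_{\{k=l\}}\,q_0\,MP(t_k,s_k)\cdots MP(t_1,s_1)\bs1 .
\]
Finally, \eqref{eq:tangent} gives $\bs y(s,t)=e^{-(t-s)}\sum_k\int_{s<t_1<\dots<t_k<t}\bs y_{t_1\dots t_k}$, with $\|\bs y_{t_1\dots t_k}\|_n\le\|W\|^k\|\bs\zeta\|_n$. Dominated convergence on the events above yields the second limit.
\end{proof}

\subsection{Grading by the number of leaves}
Define $Q_\rho=\sum_{k\text{ odd}}B_k\Delta_\rho^{k-1}$ and $Q=Q_1$. Then \eqref{eq:DE} takes the linear form
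\begin{equation}\label{eq:lin}
\Delta_\rho=\rho q_0e_0+\cK(Q_\rho\Delta_\rho).
\end{equation}

\begin{lemma}\label{lem:grade}
There are kernels $D_N\ge0$ with positive semi-definite components such that $\Delta_\rho=\sum_{N\ge1}\rho^ND_N$ for all $\rho\in(0,1]$. The kernels $Q_\rho$, $P$, $f''(\Delta)$ belong to $\cS$, and $b_0\le B_1\le Q_\rho\le Q\le P\le1$. The kernels $\Gamma=\sum_NND_N$ and $\Gamma^{(2)}=\sum_NN(N-1)D_N$ are locally bounded and satisfy
\begin{equation}\label{eq:Gamma}
\Gamma=q_0e_0+\cK(P\Gamma),\qquad\Gamma^{(2)}=\cK\big(P\Gamma^{(2)}+f''(\Delta)\Gamma^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Only even powers occur in $Q_\rho$, so $B_1\le Q_\rho\le f'(\Delta_\rho)\le1$. By \eqref{eq:lin}, $\Delta_\rho>0$. Let $U_0=0$ and $U_{j+1}=\rho q_0e_0+\cK f(U_j)$. Since $0\le f'\le1$, induction gives $U_j\ge0$ and $0\le\Delta_\rho-U_j\le\cK^j\Delta_\rho$, which tends to zero. The function $f$ does not depend on $\rho$. Hence $U_j$ is a power series in $\rho$ without constant term, whose coefficients belong to $\cS$ and increase with $j$. Their limits are the $D_N$.

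It follows that $\Delta_\rho\in\cS$ and that $\Delta_\rho$ increases with $\rho$. The second assertion follows from the series, continuity being a consequence of \eqref{eq:price} and $Q_\rho=f(\Delta_\rho)/\Delta_\rho$. To get \eqref{eq:Gamma}, differentiate \eqref{eq:DE} once and twice at $\rho<1$, solve the resulting linear equations by their Neumann series, and let $\rho\uparrow1$ by monotone convergence.
\end{proof}

The iteration shows that $D_N$ is a sum over rooted trees with $N$ leaves. A leaf carries $q_0e_0$, and a vertex with $k$ children applies $\cK_{B_k}$ to the product of their values.

\section{A pinning inequality for linear two-time equations}\label{sec:pin}

In this section the constants depend only on $M$ and $b_0$, unless stated otherwise.

\begin{definition}
A \emph{multiplier} is a kernel $A\in\cS$ with $b_0\le A\le1$. An \emph{$A$-kernel} is the solution of $U=u_0e_0+\cK_AU$ for some $u_0>0$. We put $z_A(r,t)=\sum_{k\ge0}\max_aZ_A^k(r,t)_a$.
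\end{definition}

Thus $\Delta_\rho$ is a $Q_\rho$-kernel and $\Gamma$ is a $P$-kernel. As the entries of $M$ are positive, the components of $Mv$ are comparable with each other for $v\in\RR_+^p$. Therefore
\begin{equation}\label{eq:comp}
U_a(t,t)\asymp|U|(t),\qquad\sum_kZ_A^k(r,t)_a\asymp z_A(r,t)\qquad\text{for all }a\in[p].
\end{equation}

\subsection{A Hilbert space representation}
Let $\cH$ be a separable real Hilbert space of infinite dimension. Since $A\in\cS$, there are continuous curves $\psi_b$ in $\cH$ with $\langle\psi_b(t),\psi_b(s)\rangle=A_b(t,s)$. Choose isometries $\mathcal J_1,\dots,\mathcal J_p:\cH\otimes\cH\to\cH$ whose ranges are orthogonal to each other and to an infinite-dimensional subspace $\cH_0$. On $\cH^p$, with norm $\max_a\|w_a\|$, define
\[
(\mathcal B(t)w)_a=\sum_b\sqrt{M_{ab}}\,\mathcal J_b(\psi_b(t)\otimes w_b).
\]
Then
\begin{equation}\label{eq:gram}
\big\langle(\mathcal B(t)w)_a,(\mathcal B(s)w')_a\big\rangle=\sum_bM_{ab}A_b(t,s)\langle w_b,w_b'\rangle ,
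\end{equation}
and $\|\mathcal B(t)\|\le\bar g$, where $\bar g^2$ is the largest row sum of $M$. Let $\Pi_A(t,r)$ be the propagator of $\dot w=-w+\mathcal B(t)w$.

\begin{lemma}\label{lem:lin}
Let $A$ be a multiplier and $U$ an $A$-kernel. There is $\eta_0\in(0,1]$, depending only on $M$, such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item $|U|(t)\asymp|U|(r)$ if $|t-r|\le1$, and $U(t,s)\ge c|U|(r)$ if $|t-r|,|s-r|\le\eta_0$.
\item For $r\le t$,
\[
c\,z_A(r,t)\le\frac{|U|(t)}{|U|(r)}\le\|\Pi_A(t,r)\|^2\le C(1+t-r)\,z_A(r,t).
\]
\item If $F\in\cS$ and $V$ is the locally bounded solution of $V=\cK(AV+F)$, then
\[
|V|(t)^{1/2}\le\bar g\int_0^t\|\Pi_A(t,r)\|\,|F|(r)^{1/2}dr .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(t)=\Pi_A(t,0)w(0)$, where $w_a(0)\in\cH_0$ has squared norm $u_0$. By Duhamel's formula and \eqref{eq:gram}, the kernel $\langle w_a(t),w_a(s)\rangle$ solves the equation of $U$, so it equals $U$. Item (i) follows from $\|\dot w\|\le(1+\bar g)\|w\|$ and \eqref{eq:comp}. The middle inequality in (ii) is immediate.

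For the last inequality in (ii), put $L=t-r$ and expand
\[
\Pi_A(t,r)=\sum_{k\ge0}e^{-L}\int_{r<t_1<\dots<t_k<t}\mathcal B(t_k)\cdots\mathcal B(t_1).
\]
By \eqref{eq:gram}, \eqref{eq:Z} and $A\ge0$, the squared operator norm of the $k$-th term is at most $z_k=\max_aZ_A^k(r,t)_a$. We have $z_0=e^{-2L}$ and $z_k^{1/2}\le e^{-L}(\bar gL)^k/k!$, which is at most $2^{-k}z_0^{1/2}$ when $k>2e\bar gL$. The Cauchy--Schwarz inequality, applied to the other terms, gives
\[
\|\Pi_A(t,r)\|\le\sum_kz_k^{1/2}\le\big((1+2e\bar gL)^{1/2}+1\big)\,z_A(r,t)^{1/2}.
\]

For the first inequality in (ii), note that for $0<\eta\le r$,
\begin{equation}\label{eq:box}
\cK\big(1_{[r-\eta,r]^2}\bs1\big)\ge c\,(1-e^{-\eta})^2e_r .
\end{equation}
Let $\tilde U=U1_{[r,\infty)^2}$. We claim that $\tilde U\ge c|U|(r)e_r+\cK_A\tilde U$. If $r\ge\eta_0$, keep in $\cK_AU$ only the contributions of $[r-\eta_0,r]^2$ and $[r,\infty)^2$, and use (i), \eqref{eq:box} and $A\ge b_0$. If $r<\eta_0$, use instead $u_0e_0\ge c|U|(r)e_r$. Iterating the claim gives $\tilde U\ge c|U|(r)\sum_k\cK_A^ke_r$, and we conclude by \eqref{eq:comp}.

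For (iii), choose continuous curves $\sigma_a$ in $\cH_0$ with Gram kernels $(MF)_a$. The solution of $\dot w=-w+\mathcal Bw+\sigma$, $w(0)=0$, has Gram kernel $V$. It equals $\int_0^t\Pi_A(t,r)\sigma(r)\,dr$.
\end{proof}

The last bound in (ii) compares an operator norm with an $L^2$ norm degree by degree, in the manner of Haagerup's inequality \cite{Haa}. It matters below that the loss is no worse than linear in $t-r$.

\subsection{The pinning inequality}

\begin{proposition}\label{prop:pin}
Let $A\le A'$ be multipliers, $U$ an $A$-kernel and $V$ an $A'$-kernel. Let $s\ge0$ and $\kappa,\eta>0$. Assume that $A'-A\ge\kappa$ on $\{(t,t'):t,t'\ge s,\ |t-t'|\le\eta\}$. Then there is $c>0$, depending only on $M,b_0,\kappa,\eta$, such that
\[
\frac{|V|(t)}{|U|(t)}\ge c\,e^{c(t-s)}\,\frac{|V|(s)}{|U|(s)}\qquad\text{for all }t\ge s .
\]
\end{proposition}

\begin{proof}
We may assume $\eta\le\eta_0$. Put $r_j=s+j$. The squares $[r_j-\eta,r_j]^2$, $j\ge1$, have disjoint interiors. By Lemma~\ref{lem:lin}(i) and \eqref{eq:box},
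\[
\cK\big((A'-A)V\big)\ge c\sum_{j\ge1}|V|(r_j)\,e_{r_j}.
\]
Since $V=v_0e_0+\cK((A'-A)V)+\cK_AV$, we have $V\ge\sum_k\cK_A^k\,\cK((A'-A)V)$. Evaluating at $(r_l,r_l)$ and using \eqref{eq:comp},
\[
|V|(r_l)\ge c\sum_{j=1}^{l-1}z_A(r_j,r_l)\,|V|(r_j).
\]
By Lemma~\ref{lem:lin}(ii), $z_A(r_j,r_l)\ge c(l-j)^{-1}|U|(r_l)/|U|(r_j)$. Hence $H_l=|V|(r_l)/|U|(r_l)$ satisfies, for some $c_0\in(0,1]$,
\[
H_l\ge c_0\sum_{j=1}^{l-1}\frac{H_j}{l-j}.
\]
Choose an integer $L$ with $c_0\sum_{k=1}^Lk^{-1}\ge2$. Then $H_l\ge c_0H_1/L$ for $1\le l\le L$, and $H_l\ge2\min_{l-L\le j<l}H_j$ for $l>L$. By induction, $H_l\ge2^{\lfloor(l-1)/L\rfloor}c_0H_1/L$. Lemma~\ref{lem:lin}(i) gives $H_1\ge cH_0$ and extends the bound to all $t\ge s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The constants now depend on $M,\phi,q_0$. Put $m(t)=|\Gamma|(t)$. By Proposition~\ref{prop:mf}, \eqref{eq:Gamma} and \eqref{eq:comp},
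\begin{equation}\label{eq:dict}
\sC_\rho=\sum_a\pi_a\Delta_{\rho,a},\qquad\chi(s,t)^2\asymp z_P(s,t),\qquad\chi(0,t)^2\asymp m(t).
\end{equation}

\subsection{The threshold}
The Perron--Frobenius theorem gives $g^{2k}\le\max_a(M^k\bs1)_a\le Cg^{2k}$. Hence, if a multiplier satisfies $A\ge\theta^2$ on $[r,t]^2$ and $L=t-r$,
\begin{equation}\label{eq:bessel}
e^{-2L}I_0(2\theta gL)\le z_A(r,t)\le Ce^{-2L}I_0(2gL).
\end{equation}
Recall also that $P\ge Q\ge B_1$, and that $\beta_1$ is decreasing with $\beta_1(0)=1$.

Let $g\le1$. The upper bound in \eqref{eq:bessel} gives $|\Delta|(t)\le q_0z_Q(0,t)\to0$ and $\lambda_+\le g-1$. For each $\theta<1$, we then have $P\ge\theta^2$ on $[r,\infty)^2$ for some $r$. Since $m(t)\ge c\,m(r)z_P(r,t)$ by Lemma~\ref{lem:lin}(ii), we get $\lambda_-\ge\theta g-1$. This proves the first assertion of the theorem.

From now on $g>1$. Choose $\delta\in(0,q_0)$ such that $\theta=\beta_1(\delta)>1/g$. Suppose that $|\Delta|(t)<\delta$, and let $r$ be the last time before $t$ at which $|\Delta|=\delta$. Then $Q\ge\theta^2$ on $[r,t]^2$. As $\theta g>1$, the left-hand side of \eqref{eq:bessel} is bounded below uniformly in $L$. By Lemma~\ref{lem:lin}(ii), $|\Delta|(t)\ge c\delta$. Together with Lemma~\ref{lem:lin}(i), this yields
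\begin{equation}\label{eq:strip}
\Delta(t,s)\ge c\qquad\text{whenever }|t-s|\le\eta_0 .
\end{equation}
Item (a) follows from \eqref{eq:strip} and \eqref{eq:apriori}.

\subsection{Positivity of the Lyapunov exponent}
We have
\[
P-Q=\sum_{k\text{ odd}}(k-1)B_k\Delta^{k-1}\ge2b_0\Delta^2 .
\]
By \eqref{eq:strip}, Proposition~\ref{prop:pin} applies to $(U,V)=(\Delta,\Gamma)$ for every $s$. Since $|\Delta|\asymp1$,
\begin{equation}\label{eq:growth}
m(t)\ge c\,e^{c(t-s)}m(s),\qquad0\le s\le t .
\end{equation}
Lemma~\ref{lem:lin}(ii) and \eqref{eq:dict} give $\chi(s,t)^2\ge c(1+t-s)^{-1}m(t)/m(s)$. This proves (b).

\subsection{Small trees are negligible}
For $a\in[p]$ and $t\ge0$, let $N_{a,t}$ be a random integer with
\[
\PP(N_{a,t}=N)=D_{N,a}(t,t)/q_a(t).
\]
By Lemma~\ref{lem:grade}, \eqref{eq:comp} and $q_a\asymp1$, we have $\EE\rho^{N_{a,t}}=\Delta_{\rho,a}(t,t)/q_a(t)$ and $\EE N_{a,t}\asymp m(t)$.

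\begin{lemma}\label{lem:second}
$\EE N_{a,t}^2\le C\,m(t)^2$.
\end{lemma}

\begin{proof}
The kernel $F=f''(\Delta)\Gamma^2$ belongs to $\cS$, and $|F|(r)\le Cm(r)^2$. By Lemma~\ref{lem:lin}(ii), $\|\Pi_P(t,r)\|^2\le C(1+t-r)m(t)/m(r)$. Lemma~\ref{lem:lin}(iii) applied to \eqref{eq:Gamma}, followed by \eqref{eq:growth}, gives
\[
|\Gamma^{(2)}|(t)^{1/2}\le C\int_0^t\big((1+t-r)\,m(t)\,m(r)\big)^{1/2}dr\le C\,m(t).
\]
Thus $\EE N_{a,t}^2\le C(m(t)^2+m(t))$, and $m(t)\ge c$ by \eqref{eq:growth}.
\end{proof}

\begin{lemma}\label{lem:small}
Let $r\ge0$ and $\rho\in(0,1)$ satisfy $(1-\rho)\max(m(r),2)\ge1$. Then $|\Delta_\rho|(t)\le Ce^{-c(t-r)}$ for all $t\ge r$, with $c,C$ independent of $r$ and $\rho$.
\end{lemma}

\begin{proof}
For $t\ge r$, \eqref{eq:growth} gives $m(t)\ge c\max(m(r),2)$, so that $(1-\rho)\EE N_{a,t}\ge c$. By Lemma~\ref{lem:second} and the Paley--Zygmund inequality, $N_{a,t}\ge\frac12\EE N_{a,t}$ with probability at least $c$. On this event $\rho^{N_{a,t}}\le e^{-(1-\rho)N_{a,t}}\le e^{-c}$. Hence $(\Delta-\Delta_\rho)(t,t)\ge c$ for all $t\ge r$.

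By the Lipschitz bound \eqref{eq:apriori}, there is a constant $\eta>0$ such that $(\Delta-\Delta_\rho)(t,t')\ge c$ when $t,t'\ge r$ and $|t-t'|\le\eta$. On this set,
\[
Q-Q_\rho\ge b_0(\Delta^2-\Delta_\rho^2)\ge b_0(\Delta-\Delta_\rho)^2\ge c .
\]
Apply Proposition~\ref{prop:pin} to $(U,V)=(\Delta_\rho,\Delta)$ from time $r$, and use $|\Delta_\rho|\le|\Delta|\le C$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}}
The lower bounds in (c) and (d) hold because $\Delta_\rho\ge0$.

Fix $c_1\in(0,1]$ so small that $m(r)\ge c_1e^{c_1r}$ for all $r$ and that Lemma~\ref{lem:small} holds with exponent $c_1$. Given $\rho$, define $r\ge0$ by $c_1e^{c_1r}=(1-\rho)^{-1}$. Then $|\Delta_\rho|(t)\le Ce^{-c_1(t-r)}$ for $t\ge r$, and the same bound is trivial for $t\le r$. This proves (c).

For (d), let $s\le t$ and put $r=(s+t)/2$, $R=\max(m(r),2)$ and $\rho=1-1/R$. Since $\rho^{-R}\le4$, Lemma~\ref{lem:small}, Markov's inequality and \eqref{eq:growth} give
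\[
\PP(N_{a,t}\le R)\le4\,\EE\rho^{N_{a,t}}\le Ce^{-c(t-r)},\qquad
\PP(N_{a,s}>R)\le C\,\frac{m(s)}{m(r)}\le Ce^{-c(r-s)} .
\]
Each $D_{N,a}$ is positive semi-definite. Splitting the sum at $R$ and using the Cauchy--Schwarz inequality on each part,
\[
\sum_ND_{N,a}(t,s)\le\sum_N\big(D_{N,a}(t,t)D_{N,a}(s,s)\big)^{1/2}\le C\,\PP(N_{a,t}\le R)^{1/2}+C\,\PP(N_{a,s}>R)^{1/2}.
\]
The left-hand side is the $a$-th component of $\Delta(t,s)$, and the right-hand side is at most $Ce^{-c(t-s)}$. \qed

\appendix

\section{Proof of Theorem~\ref{thm:crit}}\label{app}

Here $p=1$, $M=g^2$ and $g=1+\eps$ with $\eps$ small. The constants $c,C$ depend only on $\phi$, and $\|\cdot\|$ is the $L^2$ norm. The symbols $o(1)$ and $o(T)$ refer to $T\to\infty$ at fixed $\eps$ and $q_0$. Put
\[
\alpha(t)=g\,\beta_1(q(t)),\qquad\gamma(T)=\frac1T\int_0^T(1-\alpha(t))\,dt .
\]

\subsection*{Step 1: a priori bounds}
By \ref{A3}, $|\phi(x)|\le|x|$, and $x^2-\phi(x)^2\ge cx^4$ near the origin. As $\phi$ is bounded, it follows that $\|\phi(X)\|^2\le q\,(1-c\min(q,1))$. From $\frac d{dt}\|X\|\le-\|X\|+g\|\phi(X)\|$ we deduce $(\log q)'\le2\eps-c\min(q,1)$. Hence $q\le C\eps$ after some time $t_0$.

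Next, $0\le1-\phi'(x)\le Cx^2$, and $\beta_1(q(t))=\EE\phi'(X(t))$. Moreover, $(P-B_1)(t,s)$ is the covariance of $\phi'(X(t))$ and $\phi'(X(s))$. For times larger than $t_0$, we thus have
\begin{equation}\label{eq:near}
\eps-Cq\le\alpha-1\le\eps,\qquad|\alpha-1|\le C\eps,\qquad B_1\le Q\le P\le(1+C\eps^2)^2B_1 .
\end{equation}

\subsection*{Step 2: reduction to a bound on $\gamma$}
By \eqref{eq:Z},
\[
z_{B_1}(t_0,T)=e^{-2(T-t_0)}I_0\Big(2\int_{t_0}^T\alpha\Big)=e^{-2T\gamma(T)+o(T)} .
\]
By Lemma~\ref{lem:lin}(ii) and Theorem~\ref{thm:main}(a), $z_Q(t_0,T)=e^{o(T)}$ and $z_P(t_0,T)=m(T)e^{o(T)}$. The inequality $B_1\le Q$ therefore gives
\begin{equation}\label{eq:gpos}
\liminf_{T\to\infty}\gamma(T)\ge0 .
\end{equation}
The upper bound on $P$ in \eqref{eq:near} gives $(2T)^{-1}\log m(T)\le-\gamma(T)+C\eps^2+o(1)$. Hence $\lambda_+\le C\eps^2$.

Write $Q=B_1(1+u)$ on $[t_0,\infty)^2$. Then $0\le u\le1$ and $P\ge B_1(1+3u)$, so $Q^2\le B_1P$. The Cauchy--Schwarz inequality in \eqref{eq:Z} gives $z_Q^2\le z_{B_1}z_P$ at $(t_0,T)$. Thus $\lambda_-\ge\liminf\gamma$, and it remains to show that $\liminf\gamma\ge c\eps^2$.

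\subsection*{Step 3: the trajectory is often slow}
We have $\|\dot X+X\|^2=g^2qQ(t,t)\le q(\alpha^2+C\eps^2)$ for $t\ge t_0$. Expanding the square and using \eqref{eq:near},
\[
\|\dot X\|^2/q+(\log q)'\le2(\alpha-1)+C\eps^2 .
\]
Since $\log q$ is bounded and $q\le C\eps$, this inequality and \eqref{eq:gpos} give the first of the two bounds
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|\dot X\|^2\le C\eps^3,\qquad\liminf_{T\to\infty}\frac1T\int_0^Tq\ge c\eps .
\]
The second one follows from \eqref{eq:gpos} and the first inequality in \eqref{eq:near}. As $q\le C\eps$, there is $c_1>0$ such that $\{q\ge c_1\eps\}$ has lower density at least $2c_1$. The upper time average of $r\mapsto\int_r^{r+\delta/\eps}\|\dot X\|$ is at most $C\delta\sqrt\eps$. By Markov's inequality, for a small constant $\delta\in(0,1]$ the set
\[
\cG=\Big\{r\ge t_0:\ q(r)\ge c_1\eps,\ \int_r^{r+\delta/\eps}\|\dot X\|\le\tfrac12\sqrt{c_1\eps}\Big\}
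\]
has lower density at least $c_1$. For $r\in\cG$ and $r'\in[r,r+\delta/\eps]$, we have $\Delta(r,r')\ge q(r)/2$. Hence
\begin{equation}\label{eq:source}
(B_3\Delta^3)(r,r')\ge c\,\eps^2q(r).
\end{equation}

\subsection*{Step 4: a renewal inequality}
By \eqref{eq:DE}, $\Delta\ge\sum_k\cK_{B_1}^k\cK(B_3\Delta^3)$. With $\Lambda_r=\int_r^t\alpha$, this reads
\[
q(t)\ge g^2\iint_{[0,t]^2}e^{-(t-r)-(t-r')}I_0\big(2\sqrt{\Lambda_r\Lambda_{r'}}\big)\,(B_3\Delta^3)(r,r')\,dr\,dr' .
\]
Restrict the integral to $r\in\cG$, $r\le t-\eps^{-2}$ and $r'\in[r,r+\delta/\eps]$. In this range,
\[
\Lambda_r+\Lambda_{r'}-2\sqrt{\Lambda_r\Lambda_{r'}}\le\frac{(\Lambda_r-\Lambda_{r'})^2}{\Lambda_r}\le C,\qquad\int_r^{r'}|\alpha-1|\le C .
\]
The factor in front of $B_3\Delta^3$ is therefore at least $c(t-r)^{-1/2}\exp\big(2\int_r^t(\alpha-1)\big)$. By \eqref{eq:source}, the function $H(t)=q(t)e^{2t\gamma(t)}$ satisfies
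\begin{equation}\label{eq:renewal}
H(t)\ge c\,\eps\int_{\cG\cap[0,t-\eps^{-2}]}\frac{H(r)}{\sqrt{t-r}}\,dr .
\end{equation}

\subsection*{Step 5: conclusion}
This is a pinning problem on a set of positive density, as in \cite{JRV}. Fix $\Theta\ge1$. Choose $t_0=\tau_0<\tau_1<\cdots$ such that each $\cG\cap[\tau_j,\tau_{j+1}]$ has measure $\Theta\eps^{-2}$. For large $j$, we have $\tau_j\le2j\Theta\eps^{-2}/c_1$. Let $H_j>0$ be the minimum of $H$ on $[\tau_{2j},\tau_{2j+1}]$. By \eqref{eq:renewal},
\begin{equation}\label{eq:block}
H(t)\ge c\,\Theta\eps^{-1}(t-\tau_{2j})^{-1/2}H_j\qquad\text{for }t\ge\tau_{2j+2}.
\end{equation}
In particular, $H_{j+1}\ge c\,\Theta\eps^{-1}(\tau_{2j+3}-\tau_{2j})^{-1/2}H_j$. For large $l$,
\[
\sum_{j<l}(\tau_{2j+3}-\tau_{2j})\le2\tau_{2l+1}\le Cl\,\Theta\eps^{-2}.
\]
The inequality of arithmetic and geometric means then gives $H_l\ge(c\sqrt\Theta)^lH_0$. Choose $\Theta$, depending only on $\phi$, such that $c\sqrt\Theta\ge e$. For large $T$, the integer $l=\lfloor c_1\eps^2T/(5\Theta)\rfloor$ satisfies $\tau_{2l+2}\le T$. By \eqref{eq:block}, $\log H(T)\ge l-o(T)$. Hence $\liminf\gamma\ge c_1\eps^2/(10\Theta)$, which completes the proof. \qed

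\end{document}
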